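\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{df}{Definition}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\U}{\mathbb{U}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ho}{\mathbin{\hat{\otimes}}}
\newcommand{\hd}[1]{\medskip\noindent{\it #1}.}

\title{\bf Invariant norms and tensor products in the completed cohomology of $U(n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
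\maketitle

\begin{abstract}
Let $U$ be a definite unitary group in $n$ variables over a totally real field $F$, split above $p$. Sorensen attached to a classical point $x$ of its eigenvariety an admissible unitary completion $B(\rho_x)$ of the Breuil-Schneider representation, and asked whether it is a completed tensor product over the places above $p$. We construct local factors and prove, for all $n$, $F$ and $p$, that their completed tensor product maps continuously onto $B(\rho_x)$. The map is an isomorphism if $B(\rho_x)$ is irreducible, and also if all local factors but one are irreducible. Nothing is assumed about the residual Galois representation. The argument applies to any product of $p$-adic reductive groups. Its main ingredient is a Schur lemma modulo $p$ for Banach representations with an infinitesimal character, which we derive from the geometry of the Fargues-Fontaine curve.
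\end{abstract}

\section{Introduction}

A classical automorphic representation is the tensor product of its local components. The $p$-adic Langlands program predicts the same for the Banach representations in completed cohomology. Here the statement is far from formal, because a norm on a tensor product need not be controlled by its restrictions to the factors. This paper establishes such control for definite unitary groups of any rank.

\hd{Invariant norms} We use the setting of [Sor]. Let $\K|F$ be a CM extension, and let $U_{/F}$ be a unitary group attached to it, compact at infinity. We assume that each $v|p$ splits in $\K$, and that $G_v=U(F_v)\simeq \GL_n(\K_{\tilde v})$ for a chosen $\tilde v|v$. Fix a tame level $K^p$ which is hyperspecial at all non-split places. A point $x$ of the eigenvariety, defined over a large enough finite extension $L|\Q_p$, gives a Galois representation $\rho_x$ of $\Gamma_\K$ and a Hecke eigenspace $\mathcal B_x$ in the completed cohomology $\tilde H^0(K^p)$.

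Suppose that $x$ is classical of regular weight, that $\rho_x$ is irreducible, and that the automorphic representation $\pi_x$ has multiplicity one. We call such a point {\it good}. Let
$$
V_v=\widetilde{BS}(\rho_x|_{\Gamma_{\K_{\tilde v}}})=W_v\otimes\pi_{x,v}
$$
be the locally algebraic representation of [BrSc], normalized as in [Sor]. Its smooth part is irreducible and generic. The main theorem of [Sor] provides an admissible unitary completion $B(\rho_x)$ of $V=\otimes_{v|p}V_v$, whose regular-algebraic vectors are exactly $V$, such that
$$
B(\rho_x)\otimes(\otimes_{v\nmid p}\pi_{x,v}^{K_v})\overset{\sim}{\longrightarrow}\overline{\mathcal B_x^{ralg}}.
$$
In particular each $V_v$ has an invariant norm. This existence statement was later extended by patching, in [CEGGPS] and [Py].

\hd{The factorization problem} Two questions about the completion itself are raised in [Sor]. Is it a completed tensor product over $v|p$? Does it depend only on the local Galois representations? We address the first. For $n=2$ and $p$ totally split one can use the $p$-adic correspondence for $\GL_2(\Q_p)$, as in [ChS] and [GN]. We will not have a correspondence at our disposal.

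Pick a nonzero $f^v\in\otimes_{v'\neq v}V_{v'}$, and let $B_v(\rho_x)$ be the closure of $V_v\otimes f^v$ in $B(\rho_x)$. As a completion of $V_v$ it is independent of $f^v$. Throughout, a Banach representation is called {\it irreducible} if it is topologically irreducible after every finite extension of $L$.

\medskip\noindent{\bf Theorem A}. {\it Let $x$ be a good point.
\begin{itemize}
\item[(1)] $B_v(\rho_x)$ is an admissible unitary representation of $G_v$, whose locally algebraic vectors are exactly $V_v$.
\item[(2)] The identity of $V$ extends to a continuous \underline{surjection}
$$
\hat\otimes_{v|p}B_v(\rho_x)\longrightarrow B(\rho_x).
$$
\item[(3)] This is a topological isomorphism if $B(\rho_x)$ is irreducible, or if $B_v(\rho_x)$ is irreducible for all $v$ with at most one exception.
\item[(4)] $B(\rho_x)$ is irreducible if and only if every $B_v(\rho_x)$ is.
\end{itemize}}

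\noindent Concretely, (2) is the inequality $\|\otimes_v f_v\|\leq c\prod_v\|f_v\otimes f^v\|$ for $p$-adic sup-norms of automorphic forms, with $c$ independent of the level at $p$. In [Sor] the factorization is predicted when the local Galois representations are irreducible, and the local factors are then expected to be irreducible too. By (3), irreducibility alone implies the factorization.

We fall short of a complete answer: we do not prove injectivity in (2) when two or more local factors are reducible, nor the expected irreducibility. We also prove nothing about the second question.

\hd{A local statement} For a connected reductive group $G$ over $\Q_p$, let $d_G$ be the dimension of its flag variety over $\bar\Q_p$. We write $G$ for $G(\Q_p)$ as well. An absolutely irreducible locally algebraic representation $W\otimes\pi$ is {\it large} if $\dim\pi^{H^{p^m}}\gg p^{md_G}$ as $m\to\infty$, for a uniform open subgroup $H$. For $\GL_n$ over a $p$-adic field this holds whenever $\pi$ is generic, by the character expansion of [Ho] and the theorem of [Ro] on its leading term.

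\medskip\noindent{\bf Theorem B}. {\it Let $G=G_1\times\cdots\times G_l$, and let $V_i$ be a large representation of $G_i$. Let $\Pi$ be an admissible unitary completion of $V=\otimes V_i$ whose locally analytic vectors have an infinitesimal character. Define $\Pi_i$ as the closure of a copy of $V_i$, as above.
\begin{itemize}
\item[(1)] Each $\Pi_i$ is admissible, and the identity of $V$ extends to a continuous surjection $\hat\otimes\,\Pi_i\to\Pi$.
\item[(2)] If all $\Pi_i$ but at most one are irreducible, this map is an isomorphism. If all are irreducible, so is $\Pi$.
\item[(3)] If $\Pi$ is irreducible, then after a finite extension of $L$ it is a completed tensor product of irreducible admissible representations of the $G_i$. If moreover $\dim\Hom_G(V,\Pi)=1$, every $\Pi_i$ is irreducible.
\end{itemize}}

\hd{Schur's lemma modulo $p$} The dimension of a finitely generated $\F_p[[H]]$-module is the Krull dimension of its associated graded module. A nonzero module $Y$ is {\it critical} if all its proper quotients have smaller dimension. In that case the partially defined endomorphisms form a division ring,
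$$
E(Y)=\varinjlim_{0\neq Y'\subset Y}\Hom_{\F_p[[H]]}(Y',Y).
$$

\noindent{\bf Theorem C}. {\it Let $\Pi$ be an admissible Banach representation of $G$ whose locally analytic vectors have an infinitesimal character. Let $M$ be a finitely generated $\Z_p[[H]]$-lattice in its dual. Then $E(Y)$ is a finite field, for every critical subquotient $Y$ of $M/pM$.}

\medskip\noindent In characteristic zero, Schur's lemma holds without an infinitesimal character [DS]. Modulo $p$ some hypothesis is needed, as $Y=\F_p[[H]]$ shows. We attach to $Y$ a set of Higgs fields on the Fargues-Fontaine curve. The infinitesimal character forces them to be nilpotent, and this implies that one of them has an orbit of dimension at least $2\dim Y$. A transcendental element of $E(Y)$ would yield a polynomial of low degree which is very small on such an orbit. A zero estimate excludes this.

\hd{Earlier work} One step of the proof is the bound $\dim Y\leq d_G$. Dospinescu, Pa\v sk\=unas and Schraen proved $\dim Y<2d_G$ and asked for this bound [DPS2]. Sorgdrager obtained it for $\GL_2$ and quaternion units when $p>2$ [Sg]. See [ZH] and [DLLM] for further results in rank one. The idea of transporting Casimir relations to characteristic $p$ at many radii comes from [Sg], and Lemma \ref{basis} is a form of a result there. Proposition \ref{rank} is modeled on Laumon's theorem on the global nilpotent cone [La]. Higgs bundles on the Fargues-Fontaine curve are also studied in [Fo]. Our use of the abelian groups $H^{p^m}/H^{p^{2m}}$ imitates Howe's Kirillov theory, and the auxiliary polynomial is borrowed from transcendence theory.

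\section{Hecke eigenspaces}

In this section we reduce Theorem A to Theorem B. The remaining sections are purely local.

\subsection{Conventions}

We use the following facts from [ST1], [ST2] and [DS]. Admissible Banach representations form an abelian category, dual to a category of noetherian modules. Thus morphisms have closed image, and closed subrepresentations satisfy the descending chain condition. An irreducible one has only scalar endomorphisms. After enlarging $L$, a nonzero one contains an irreducible one.

We say that $\Pi$ {\it has an infinitesimal character} if $Z(\g)$ acts by scalars on $\Pi^{an}$, or equivalently on its dual $D(H)\otimes_{\Z_p[[H]]}\Pi^*$. Here $\g$ is the Lie algebra over $\Q_p$, and $D(H)$ is the distribution algebra. The property passes to subquotients.

\subsection{The infinitesimal character}

The next lemma is the method of [DPS1] and [PQ]. We recall the proof to make clear that it needs no further hypothesis on $U$.

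\begin{lem}\label{inf}
$\mathcal B_x$ has an infinitesimal character.
\end{lem}

\begin{proof}
Take $H\subset\prod G_v$ so small that $\tilde H^0(K^p)$ is a finite sum of copies of $\mathcal C(H,L)$. Suppose $u\in D(H,L)$ kills $W\otimes\tau$ for all algebraic $W$ of regular weight and all smooth $\tau$. Choose a nonzero $z_0\in Z(\g)_L$ which kills the $W$ of irregular weight. Then $z_0u$ vanishes on all locally polynomial functions, so $z_0u=0$. Since $D(H,L)$ is a domain, $u=0$.

Hence the completed spherical Hecke algebra $\mathbb T$ embeds in the product of its classical quotients of regular weight. Their Galois representations glue to a continuous determinant with values in $\mathbb T$, see [Che, Example 2.32]. Localize $\mathbb T$ at the maximal ideal of $x$. Restriction to the decomposition groups above $p$ gives a local map $R\to\mathbb T$, where $R$ is the completed tensor product of the local pseudo-deformation rings.

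The coefficients of the Sen polynomials are rigid analytic functions on the generic fiber of $R$, by [PQ, Theorem 1.1]. The Hodge-Tate weights of a classical point are a fixed shift of its highest weight. So for $z\in Z(\g)$, the Harish-Chandra isomorphism gives a rigid function $\zeta_z$ whose value at each regular classical point is the eigenvalue of $z$.

The maximal ideal of $R$ acts on the dual of the localized cohomology by matrices which are nilpotent modulo the maximal ideal of the Iwasawa algebra. They are topologically nilpotent for each of the norms defining $D(H,L)$. Therefore $\zeta_z$ acts on the locally analytic vectors, by a matrix over $D(H,L)$. By the first paragraph $z-\zeta_z=0$. On $\mathcal B_x^{an}$ the function $\zeta_z$ acts through its value at $x$.
\end{proof}

\subsection{Proof of Theorem A, granting Theorem B}

The $V_v$ are large, and $B(\rho_x)\subset\mathcal B_x$ has an infinitesimal character. In particular all its locally algebraic vectors have the weight of $x$. By [Sor] they form the space $V$, so $\dim\Hom_G(V,B(\rho_x))=1$. Theorem B now gives everything except the description of $V_v'=B_v(\rho_x)^{alg}$.

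Put $V^v=\otimes_{v'\neq v}V_{v'}$. The map $V_v'\otimes V^v\to B(\rho_x)$ is injective on $V'_v\otimes f^v$. It is therefore injective, $V^v$ being absolutely irreducible. Its image lies in $V_v\otimes V^v$, so $V_v'=V_v$. \hfill$\square$

\section{Higgs fields on the Fargues-Fontaine curve}

We prove two geometric facts. A nilpotent Higgs field depends on at most half as many parameters as the dimension of its orbit. A polynomial of low degree, in suitable coordinates, cannot be very small on the orbit of a Higgs field.

\subsection{Notation}

The letter $C$ denotes a complete algebraically closed field of characteristic $p$, with a nontrivial valuation $v$. The ring $\mathbf B$ of [FF] is a domain, complete for the Gauss valuations $v_s(\sum[a_i]p^i)=\inf(v(a_i)+is)$, $s>0$. We use the following facts about the curve $\mathcal X_C$, see [FF] and [FS, Chapter II].
\begin{itemize}
\item It is a Dedekind scheme with $H^0(\OO)=\Q_p$ and $H^0(\OO(a))=\mathbf B^{\varphi=p^a}$. The sections of a coherent sheaf form a $\Q_p$-Banach space, functorially. On $H^0(\OO(a))$ we use the norm given by $v_1$.
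\item Every vector bundle is a sum of stable bundles $\OO(\lambda)$, $\lambda\in\Q$. For $\lambda\geq0$ these are globally generated and have no $H^1$.
\item $H^0(\OO(1/h))$ is the space $\U_h(C)=\m_C$, with a formal group law in which $p$ acts by $u\mapsto u^{p^h}$. It is a Banach space for $\|u\|=v(u)^{-1/h}$. For $\U=\U_1$ we take the multiplicative law, and identify $u$ with $\log[1+u]$.
\item A morphism $\OO(1/h)\to\OO(1)$ induces a map $\U_h(C)\to\U(C)$ given by a series in $\OO_C[[u^{1/p^\infty}]]$.
\end{itemize}
We write $\mathbb D(\rho)$ for the closed ball of radius $\rho$ in any of these spaces.

Let $G$ be connected reductive over $\Q_p$, of dimension $N$. Fix a lattice $\LL\subset\g$ with basis $x_1,\dots,x_N$ and $[\LL,\LL]\subset p^2\LL$, so small that $H=\exp\LL$ is a uniform subgroup. Put $H_m=\exp(p^m\LL)$. Let $A=\F_p[\g]$ be the group algebra of the {\it additive} group $\g$, with basis $e^x$, and put $T_i=e^{x_i}-1$. The ring $A$ is perfect, and $W(A)$ is the $p$-adic completion of $\Z_p[\g]$.

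\begin{df}
A point over $C$ is a linear map $\xi:\g\to\U(C)$ with $\xi(\LL)\subset\mathbb D(1)$. It defines a homomorphism $A\to\OO_C$, $f\mapsto f(\xi)$, by $e^x\mapsto1+\xi(x)$. It is also a section of $\g^*\otimes\OO(1)$. We call $\xi$ nilpotent if every homogeneous invariant polynomial of positive degree vanishes on this section. Its rank is the rank of the matrix $(\xi([x_j,x_i]))$ over $\mathbf B$.
\end{df}

\noindent The rank is the dimension of a coadjoint orbit, so it is at most $2d_G$.

\subsection{The rank of a nilpotent point}

\begin{prop}\label{rank}
Let $\xi$ be nilpotent. Suppose that for every $\Phi\in\F_p[T_1,\dots,T_d]$, the valuation $v(\Phi(\xi))$ is the order of vanishing of $\Phi$ at the origin. Then $\xi$ has rank at least $2d$.
\end{prop}

\begin{proof}
Let $2e$ be the rank. Enlarge $C$ by a variable $\varpi$, with the Gauss valuation for which $v(\varpi)=1$. Then the residues of $T_1(\xi)/\varpi,\dots,T_d(\xi)/\varpi$ are algebraically independent over $\F_p$. Let $C_0\subset C$ be the completed algebraic closure of $\F_p((\varpi))$. We will show that all $T_i(\xi)$ lie in the completed algebraic closure $C_1$ of a field $C_0(z_1,\dots,z_h)$ with $h\leq e$. The residue field of $C_1$ has transcendence degree at most $h$, so this gives $d\leq e$.

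\smallskip\noindent{\it Step 1: the tangent bundle}. Identify $\g^*$ with $\g$. Generically $\xi$ lies in a nilpotent orbit $\mathbb O$ of dimension $2e$. This orbit is defined over $\Q_p$, as $\Q_p$ is algebraically closed in the function field of the curve. Let $\mathfrak p_y$ be the Jacobson-Morozov parabolic of $y\in\mathbb O$, say of dimension $q$. Let $Z\subset\g\times\mathbb P(\wedge^q\g)$ be the closure of the set of pairs $(y,\mathfrak p_y)$. Over $\bar\Q_p$ it is the smooth variety $G\times^P\g_{\geq2}\subset T^*(G/P)$. The canonical symplectic form of the cotangent bundle restricts to a regular $2$-form on $Z$, of weight one for the scaling of $\g$. On the open orbit this is the Kirillov form.

By properness, the parabolic attached to the generic point of $\xi$ extends over the curve. It is given by a nowhere vanishing section $w$ of $(\wedge^q\g)(a)$, for some $a$. Put
$$
\mathcal V=\g(1)\oplus(\wedge^q\g)(a),\qquad s=(\xi,w)\in H^0(\mathcal V).
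$$
Bihomogeneous generators of the ideal of $Z$ give a polynomial map $Q:\mathcal V\to\mathcal W$ to a sum of line bundles, with $Q(s)=0$. As $Z$ is smooth, $\TT=\ker(dQ_s)$ is a subbundle of $\mathcal V$ of rank $2e+1$. The action of $G$ and the scaling of $w$ give a generically surjective map $(\g\oplus\Q_p)\otimes\OO\to\TT$. So the slopes of $\TT$ are nonnegative. The $2$-form gives a generically nondegenerate map $\wedge^2(\TT/\OO w)\to\OO(1)$. Its Pfaffian shows that $h:=\deg\TT\leq e$.

\smallskip\noindent{\it Step 2: cutting it down}. Let $\EE$ have nonnegative slopes, and let $\EE'\subset\EE$ have colength one and not contain the positive part $\EE^{>0}$. Then $\EE'$ has nonnegative slopes. Otherwise its positive part would be a proper subsheaf of $\EE^{>0}$ of degree at least $\deg\EE^{>0}$, which is impossible.

Choose distinct closed points $y_1,\dots,y_h$ coming from $\mathcal X_{C_0}$. Applying the remark $h$ times, we find a coordinate of $\mathcal V$ at each $y_i$ such that the kernel $\TT'$ of the evaluation map $\TT\to\oplus_ik(y_i)$ has degree zero and nonnegative slopes. So $\TT'$ is trivial. The field $k(y_i)$ is an untilt of $C$. Hence the chosen coordinate of $s$ takes a value $z_i^\sharp$ there, with $z_i\in C$. These $z_i$ define $C_1$.

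\smallskip\noindent{\it Step 3: rigidity}. Let $C'\supset C$ be complete and algebraically closed. On $\mathcal X_{C'}$ consider the map
$$
\ell:H^0(\mathcal V)\longrightarrow H^0(\mathcal W)\oplus\bigoplus\nolimits_i k(y_i)
$$
given by $dQ_s$ and the evaluations. Its kernel $H^0(\TT')$ is finite-dimensional over $\Q_p$. Since $H^1(\TT')=0$, its image consists of all sections of the image sheaf, and so is closed. Thus the distance from any $\eta$ to $\ker\ell$ is $\ll\|\ell(\eta)\|$.

Suppose $Q(s+\eta)=0$ and the evaluations of $\eta$ vanish. For small $\eta$ we get $\|\ell(\eta)\|\ll\|\eta\|^2$, so $\eta$ has the same norm as some element of $\ker\ell$. Consequently the small values of $\|\eta\|$ which occur form a countable set.

\smallskip\noindent{\it Step 4: conclusion}. As $C_1$ is algebraically closed, the norm on $C\ho_{C_1}C$ is multiplicative [BY]. Its Berkovich spectrum $\mathcal M$ is therefore connected [Ber, Corollary 7.4.2]. Choose $C'$ so large that all residue fields of $\mathcal M$ embed in it, over the first copy of $C$. The second copy then gives, for each $\sigma\in\mathcal M$, a conjugate $s_\sigma=s+\eta_\sigma$ as in Step 3.

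The function $\sigma\mapsto\|\eta_\sigma\|$ is continuous. Indeed, if $s$ is replaced by a finite sum of terms $[a]p^i$, the difference has a Teichm\"uller expansion with bounded coefficients in $C\ho_{C_1}C$, and continuity is clear. The general case is a uniform limit. The function vanishes at the diagonal point and takes only countably many small values. So it is zero. Hence $T_i(\xi)\otimes1=1\otimes T_i(\xi)$, which means $T_i(\xi)\in C_1$.
\end{proof}

\subsection{A zero estimate}

For a polynomial $\Phi$ and a set $S$, we put $v(\Phi|S)=\inf_{u\in S}v(\Phi(u))$.

\begin{lem}\label{onevar}
Let $\Gamma\subset\mathbb D(1)\subset\U_h(C)$ be a $\Z_p$-module with basis $u_1,\dots,u_h$, such that $\|\sum a_iu_i\|\geq c_0\max|a_i|$ for some $c_0>0$. For $\Phi\in\OO_C[u^{1/p^\infty}]$ and $0<\rho\leq1$ we have
$$
v(\Phi|\Gamma+\mathbb D(\rho))\leq c\,(1+|\log\rho|)\,v(\Phi|\mathbb D(1)),
$$
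where $c\geq1$ depends only on $h$ and $c_0$.
\end{lem}

\begin{proof}
We bound the average of $v(\Phi|\gamma+\mathbb D(\rho))$ over $\gamma\in\Gamma$. This average and the right side are additive in products. After raising $\Phi$ to a power of $p$ and factoring it, we may assume $\Phi=u-\alpha$ with $\alpha\in\m_C$. We are then averaging $\min(v(\gamma-\alpha),\rho^{-h})$, while $v(\Phi|\mathbb D(1))=\min(v(\alpha),1)$.

If $v(\alpha)<1$, the average is $v(\alpha)$. In general the $\gamma$ with $v(\gamma-\alpha)\geq t$ lie in one ball of radius $t^{-1/h}$, so they have measure at most $c_0^{-h}/t$. Integrating over $t\leq\rho^{-h}$ settles the case $v(\alpha)\geq1$.
\end{proof}

We will need uniformity along a sequence of fields $C_m$. Fix a nonprincipal ultrafilter on the indices, to which ``almost all'' refers. Let $C_\infty$ be the ring of bounded sequences modulo those with ultralimit zero. It is a complete algebraically closed field, and $\U_h(C_\infty)$ is obtained from the $\U_h(C_m)$ in the same way.

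\begin{lem}\label{linear}
Let $\Psi_m:\Q_p^r\to\U(C_m)^r$ be a bounded sequence of linear maps, whose limit $\Psi$ has nonzero determinant in $\mathbf B$. There is a $c>0$ such that for each integer $b\geq1$, for almost all $m$, and for all $\Phi\in\OO_{C_m}[T_1,\dots,T_r]$,
$$
v(\Phi|\mathbb D(1))\geq c\,b^{-r}\,v(\Phi|\Psi_m(\Z_p^r)+\mathbb D(p^{-b})).
$$
\end{lem}

\begin{proof}
Work first over $C_\infty$. Refine the injection $\Psi$ to a chain $\OO^r=\EE_0\subset\cdots\subset\EE_r=\OO(1)^r$ with quotients of length one. Each $\EE_i$ has nonnegative slopes and degree $i$, so $\EE_i^{>0}\not\subset\EE_{i-1}$. For large $h$ the bundles $\EE_i^{>0}\otimes\OO(-1/h)$ are globally generated. Hence there are maps $\gamma_i:\OO(1/h)\to\EE_i$ which surject onto $\EE_i/\EE_{i-1}$. The kernel of this surjection has degree zero, and by stability it has no subsheaf of positive degree. So it is $\OO^h$. Since $H^1(\OO)=0$, we get
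$$
H^0(\EE_i)=H^0(\EE_{i-1})+\gamma_i(\U_h(C_\infty)),
$$
and $\gamma_i^{-1}H^0(\EE_{i-1})$ has dimension $h$ over $\Q_p$.

Let $D\subset\U_h(C_\infty)$ be the open submodule of limits of sequences in the unit balls. Put $S_i=\Psi(\Z_p^r)+\sum_{j\leq i}\gamma_j(D)$. Choose a lattice $\Gamma_i\subset D$ in $\gamma_i^{-1}H^0(\EE_{i-1})$, so small that $\gamma_i(\Gamma_i)\subset S_{i-1}$. By the open mapping theorem $S_r\supset\mathbb D(\rho)$ for some $\rho\leq1$. Shrink $\rho$ so that each $\gamma_i$ has norm at most $(p\rho)^{-1}$. None of this depends on $b$.

Now fix $b$. Approximate $\gamma_i$ on $\mathbb D(1)$, to within $p^{-b-1}$, by integral polynomials in $u^{1/p^\infty}$ without constant term. Lift their coefficients, and a basis of $\Gamma_i$, to $C_m$. This gives $\gamma_{i,m}$ and $\Gamma_{i,m}\subset\mathbb D(1)$. Put
$$
S_{0,m}=\Psi_m(\Z_p^r)+\mathbb D(p^{-b}),\qquad S_{i,m}=S_{i-1,m}+\gamma_{i,m}(\mathbb D(1)).
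$$
For almost all $m$, the $\Gamma_{i,m}$ satisfy the hypothesis of Lemma \ref{onevar} with a fixed $c_0$, and
$$
S_{r,m}\supset\mathbb D(\rho),\qquad S_{i-1,m}+\gamma_{i,m}(\Gamma_{i,m}+\mathbb D(\rho p^{-b}))\subset S_{i-1,m}.
$$
Indeed, the limit of a sequence of counterexamples would contradict the previous paragraph. Apply Lemma \ref{onevar} to $u\mapsto\Phi(\eta+\gamma_{i,m}(u))$, for each $\eta\in S_{i-1,m}$. This gives $v(\Phi|S_{i,m})\gg b^{-1}v(\Phi|S_{i-1,m})$. Finally $v(\Phi|\mathbb D(1))\geq\rho\,v(\Phi|\mathbb D(\rho))$, as one sees on monomials.
\end{proof}

\begin{prop}\label{zero}
Let $\xi_m$ be points over $C_m$ with limit $\xi_\infty$. Suppose $y_1,\dots,y_r\in\LL$ satisfy $\det(\xi_\infty([y_j,x_i]))_{i,j\leq r}\neq0$. For each $\epsilon>0$ there is a $c$ such that the following holds for almost all $m$. If $a\geq1$, and $\Phi\in\OO_{C_m}[T_1,\dots,T_r]$ has degree at most $a$ and a coefficient of valuation at most $a$, then
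$$
\inf_{g\in H}v(\Phi(\xi_m\circ\Ad g))\leq c\,a^{1+\epsilon}.
$$
\end{prop}

\begin{proof}
Apply Lemma \ref{linear} to the matrices $\Psi_m=(\xi_m([y_j,x_i]))$. Given $0<\delta<1$, choose $b$ such that the constant $cb^{-r}$ there is at least $p^{-\delta b}$. Let $S$ be the set of tuples $(\xi_m(\Ad(g)x_i))_{i\leq r}$ with $g\in H_b$. Put $u_j=v(\Phi|S+\mathbb D(p^{-j}))$. For $g\in H_b$, $y\in\LL$ and $j\geq b$ we have
$$
\Ad(g\exp(p^jy))x_i\equiv\Ad(g)x_i+p^j[y,x_i]\pmod{p^{j+b}\LL}.
$$
So $\eta+p^j\Psi_m(\Z_p^r)\subset S+\mathbb D(p^{-j-b})$ for $\eta\in S$. The lemma, applied to $u\mapsto\Phi(\eta+p^ju)$, yields $u_j\geq p^{-\delta b}u_{j+b}$.

Let $t$ be a real number with $1\leq t\leq v(\Phi|S)$. Let $j$ be the least positive multiple of $b$ with $p^j\geq t$. Then $u_j\geq t$, since $\Phi$ is integral. Hence $u_b\geq p^{-\delta(j-b)}t\geq t^{1-\delta}$. On the other hand, the Taylor expansion of $\Phi$ at a point of $S$ still has a coefficient of valuation at most $a$. So $u_b\leq a+ap^b$. Take $\delta$ small.
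\end{proof}

\section{Iwasawa modules with nilpotent support}

Deep inside $H$ the group law is almost additive. We use this to attach a set of points to a module in characteristic $p$, and we show that an infinitesimal character makes these points nilpotent.

\subsection{The support}

Put $\Lambda=\Z_p[[H]]$ and $\Omega=\Lambda/p$. Let $\m$ be the maximal ideal of $\Omega$, and $b_i=\exp(x_i)-1$. These rings are Auslander regular, their maximal ideals have the Artin-Rees property, and $\gr\Omega$ is a polynomial ring on the symbols of the $b_i$. Modules are finitely generated unless stated otherwise.

For $f=\sum c_xe^x$ in $A$ or in $\Z_p[\g]$, and $m$ large, define
$$
\iota_m(f)=\sum c_x\exp(p^mx).
$$
For fixed $x,y\in\g$, the elements $\exp(p^mx)\exp(p^my)$ and $\exp(p^m(x+y))$ agree modulo $H_{2m-O(1)}$. Also $g-1\in\m^{p^j}$ for $g\in H_j$. So on given elements of $A$, the map $\iota_m$ is multiplicative modulo $\m^{\tau p^m}$, for every fixed $\tau$ and large $m$. (Real exponents are rounded down.)

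For an $\Omega$-module $Y$ and $\lambda\in\Omega$, let $o(\lambda)$ be the supremum of the $t$ such that $\lambda\m^jY\subset\m^{j+t}Y$ for all $j$. Put
$$
\nu_Y(f)=\liminf_{m}p^{-m}o(\iota_m(f)),\qquad f\in A.
$$
Then $p^{-\nu_Y}$ is a submultiplicative ultrametric seminorm. Moreover $\nu_Y(f^p)=p\nu_Y(f)$, because $\iota_m(f^p)=\iota_{m+1}(f)$.

\begin{df}
The support of $Y$ consists of the points $\xi$ with $v(f(\xi))\geq\nu_Y(f)$ for all $f\in A$. We say $Y$ has nilpotent support if all these points are nilpotent.
\end{df}

\noindent By Artin-Rees this property passes to subquotients of $Y^k$. Suppose $H$ is a product of two groups, the second of which acts trivially on $Y$. Then the property also passes to $Y$ viewed as a module for the first, since a point of that support can be extended by zero.

\begin{prop}\label{generic}
Let $Y$ have nilpotent support and dimension $d\geq1$. There is a point $\xi$ of rank at least $2d$ with the following property. If $v(f(\xi))<\tau$, then $\iota_m(f)$ has rank $\gg p^{md}$ on $Y/\m^{\tau p^m}Y$, for infinitely many $m$. In particular $d\leq d_G$.
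\end{prop}

\begin{proof}
Let $\nu'(f)$ be the supremum of the $\tau\geq0$ for which this rank is $o(p^{md})$. Clearly $\nu'\geq\nu_Y$, and $\nu'$ satisfies the ultrametric inequality. We check that $\nu'(f'f)\geq\nu'(f')+\nu'(f)$. Looking at symbols, one has
$$
\m^{(a+N)p^j}\subset\sum_{|\alpha|=a}b^{p^j\alpha}\Omega\subset\m^{ap^j}.
$$
Let $\tau<\nu'(f)$ and $\tau'<\nu'(f')$. Take $j=m-i$ with $i$ fixed, and $a=\max(0,\lfloor\tau p^i\rfloor-N)$. Up to a subspace of dimension $o(p^{md})$, the image of $\iota_m(f)$ lies in $\sum b^{p^j\alpha}Y$. There are boundedly many $\alpha$, and $b^{p^j\alpha}$ commutes with $\iota_m(f')$ on the quotients in question. So $\nu'(f'f)\geq\tau+\tau'-(N+1)p^{-i}$. Let $i$ grow.

Let $\mathfrak q$ be an associated prime of $\gr Y$ of dimension $d$. Renumber the basis so that the symbols of $b_1,\dots,b_d$ are algebraically independent modulo $\mathfrak q$. Let $\Phi\in\F_p[T_1,\dots,T_d]$ have lowest form $\Phi_0$, of degree $a$. Then $\iota_m(\Phi)$ has symbol $\Phi_0^{p^m}$, which is injective on a shifted copy of $\gr\Omega/\mathfrak q$ in $\gr Y$. Thus $\nu'(\Phi)=a$. This applies to the powers of $\Phi$ too.

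The spectral radius is attained on the Berkovich spectrum [Ber, Theorem 1.3.1]. So some multiplicative semivaluation $\geq\nu'$ on $A$ agrees with $\nu'$ at $\Phi$. Taking products, one such semivaluation works for any finite set of $\Phi$. By compactness one works for all. It defines a point $\xi$ in the support, to which Proposition \ref{rank} applies.
\end{proof}

\subsection{Casimir elements}

For an integer $P\geq1$, the formula $w_P(\sum c_\alpha b^\alpha)=\min(Pv_p(c_\alpha)+|\alpha|)$ defines a valuation on $\Lambda$. Its graded ring is $(\gr\Omega)[\varepsilon]$, where $\varepsilon$ is the symbol of $p$. The completion of $\Lambda[1/p]$ is one of the Banach algebras defining $D(H)$, see [ST2].

Let $M$ be a $\Lambda$-module without $p$-torsion, and $Y=M/pM$. Choose generators $e_j$, and write $w_P$ for the quotient valuation on $M$ as well. Choose monomials $\sigma=b^\alpha e_j$, of degree $|\sigma|=|\alpha|$, whose symbols form a basis of $\gr Y$. They form a topological $\Z_p$-basis of $M$.

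\begin{lem}\label{basis}
There is a $P_0$ such that $w_P(\sum c_\sigma\sigma)=\min(Pv_p(c_\sigma)+|\sigma|)$ for $P\geq P_0$. For $\lambda\in\Lambda$, the number $o_P(\lambda)=\inf_{\mu\neq0}(w_P(\lambda\mu)-w_P(\mu))$ then satisfies
$$
\min(o(\bar\lambda),P-P_0)\leq o_P(\lambda)\leq o(\bar\lambda).
$$
\end{lem}

\begin{proof}
Choose finitely many relations among the $e_j$ whose symbols modulo $p$ generate the relations of $\gr Y$. Let $P_0$ exceed their degrees. For $P\geq P_0$ they have the same symbols with respect to $w_P$. So the graded module of $(M,w_P)$ is a quotient of $(\gr Y)[\varepsilon]$. By successive approximation, each $\mu$ has an expansion $\sum c_\sigma\sigma$ with $Pv_p(c_\sigma)+|\sigma|\geq w_P(\mu)$ for all $\sigma$. Expansions are unique, which proves the formula.

In terms of the matrix of $\lambda$, we get $o_P(\lambda)=\inf(Pv_p(\lambda_{\sigma\sigma'})+|\sigma|-|\sigma'|)$. The unit entries contribute $o(\bar\lambda)$. The others contribute at least $P-P_0$, because $o_{P_0}(\lambda)\geq0$.
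\end{proof}

We record an elementary estimate. In a complete $\Q_p$-algebra with a valuation $w$ such that $w(p)=1$, the condition $w(g-1)\geq1$ implies
\begin{equation}\label{log}
w(g^{p^k}-1)\geq k+1,\qquad w\bigl(p^{-k}(g^{p^k}-1)-\log g\bigr)\geq k.
\end{equation}
It applies to $g=[1+\xi(x)]$ with $w=v_1$, and to $g=\exp(p^mx)$ with $w=p^{-m}w_{p^m}$, for $x\in\LL$. Put $\ell_k(x)=p^{-k}(e^{p^kx}-1)\in\Q_p[\g]$.

\begin{prop}\label{nilp}
Let $M$ be a $\Lambda$-lattice in the dual of an admissible Banach representation with an infinitesimal character. Then $Y=M/pM$ has nilpotent support.
\end{prop}

\begin{proof}
For $f\in\Z_p[\g]$ put $\tilde\nu(f)=\liminf p^{-m}o_{p^m}(\iota_m(f))$. By the first part of (\ref{log}), the failure of $\iota_m$ to be multiplicative disappears in this limit. So $\tilde\nu$ defines a submultiplicative seminorm. By Lemma \ref{basis} we have $\tilde\nu(pf)=\tilde\nu(f)+1$. Thus $\tilde\nu$ extends to $W(A)[1/p]$, and on $W(A)$
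$$
\min(\nu_Y(\bar f),1)\leq\tilde\nu(f)\leq\nu_Y(\bar f).
$$
For $a\in A$ this gives $\tilde\nu([a])\geq p^j\tilde\nu([a^{1/p^j}])\geq\min(\nu_Y(a),p^j)$ for all $j$. Hence $\tilde\nu([a])=\nu_Y(a)$.

If $f=[a_0]+pf'$, then $\tilde\nu(f)\leq\nu_Y(a_0)=\tilde\nu([a_0])$, and so $\tilde\nu(pf')\geq\tilde\nu(f)$. By induction, $\tilde\nu(\sum[a_i]p^i)\leq\nu_Y(a_i)+i$ for every $i$. Therefore
\begin{equation}\label{gauss}
v_1(f(\xi))\geq\tilde\nu(f)
\end{equation}
for all $f\in W(A)[1/p]$ and all $\xi$ in the support.

Let $c(x_1,\dots,x_N)\in S(\g)$ be invariant and homogeneous of degree $e>0$, with integral coefficients. Let $z\in Z(\g)$ be its symmetrization, and put $c_k=c(\ell_k(x_1),\dots,\ell_k(x_N))$. By (\ref{log}), $w_{p^m}(\iota_m(c_k)-p^{me}z)\geq kp^m$ for large $m$. On the completion of $M[1/p]$ for $w_{p^m}$, the element $z$ acts by a scalar in $L$ independent of $m$. A fixed power of $p$ times that scalar is a $\Lambda$-endomorphism of $M$, and so does not lower $w_{p^m}$. Hence $p^{me}z$ raises $w_{p^m}$ by at least $(me-O(1))p^m$. We conclude that $\tilde\nu(c_k)\geq k$.

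Now $c_k(\xi)$ tends to $c(\xi)$ by (\ref{log}), and to zero by (\ref{gauss}).
\end{proof}

\section{Schur's lemma modulo $p$}

By Proposition \ref{nilp}, Theorem C is a special case of Proposition \ref{schur} below.

\subsection{Detecting the rank}

Let $\Delta(\xi)=\det(\xi([y_j,x_i]))_{i,j\leq r}\in\mathbf B$, for given $r\geq1$ and $y_j\in\LL$.

\begin{lem}\label{detect}
Suppose $\Delta(\xi)\neq0$. There is a $\tau\geq1$ such that for every $\tau'>0$ some $f\in A$ satisfies $v(f(\xi))<\tau$, and $v(f(\xi'))>\tau'$ for all points $\xi'$ with $\Delta(\xi')=0$.
\end{lem}

\begin{proof}
Write $\Delta_k=\det(\ell_k([y_j,x_i]))=\sum_i[f_{k,i}]p^i$ in $W(A)[1/p]$. We have $\Delta_k(\xi)\to\Delta(\xi)$ in $\mathbf B$. So for $s=1,2$ and large $k$, the number $c_s=v_s(\Delta_k(\xi))$ is independent of $k$. Choose $i$ with $v(f_{k,i}(\xi))+i=c_1$. Then $i\leq c_1$ and $c_1+i\geq c_2$, whence $v(f_{k,i}(\xi))\leq2c_1-c_2$.

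If $\Delta(\xi')=0$, then $v_1(\Delta_k(\xi'))\geq k$ by (\ref{log}). So $v(f_{k,i}(\xi'))\geq k-c_1$. Take $f=f_{k,i}$ with $k$ large.
\end{proof}

\noindent Taking $\xi'=0$ shows that $f$ lies in the augmentation ideal.

\subsection{The auxiliary polynomial}

Recall that a module is {\it pure} if its nonzero submodules all have the same dimension. Purity is preserved by extension of the coefficient field, since it is characterized by the vanishing of double Ext groups [Bj].

\begin{prop}\label{schur}
If $Y$ is critical with nilpotent support, then $E(Y)$ is a finite field.
\end{prop}

\begin{proof}
We may assume $d=\dim Y\geq1$. It suffices to show that $E(Y)$ is algebraic over $\F_p$. For then it is commutative, by Jacobson's theorem. Moreover, an element of degree $e$ has $e$ independent eigenspaces of dimension $d$ over $\bar\F_p$, so $e$ is at most the multiplicity of $Y$.

Suppose $\phi:Y'\to Y$ is transcendental. Take $\xi$ as in Proposition \ref{generic}. After renumbering the basis, there is a minor $\Delta$ of size $r=2d$ with $\Delta(\xi)\neq0$. Choose $\tau$ and $f$ by Lemma \ref{detect}, with $\tau'=(N+1)p^2\tau$.

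Let $m'$ run over the infinite set which Proposition \ref{generic} provides for $f$ and $\tau$. Define $m$, $R$ and $\kappa$ by
$$
p^{2m-2}<\tau p^{m'}\leq p^{2m}=R,\qquad\kappa=p^{m'-m}.
$$
Then $1\leq p^m/\kappa<p^2\tau$. From now on $m$ is large, implied constants do not depend on it, and scalars are extended to $k=\bar\F_p$. Put $Y_R=Y/\m^RY$.

\smallskip\noindent{\it Step 1: the pencil $\phi-z$}. We claim that, uniformly in $\zeta\in k$,
\begin{equation}\label{pencil}
\dim_kY_R/(\phi-\zeta)Y'\ll R^{d-1}.
\end{equation}
Let $q$ be the minimal polynomial of $\zeta$ over $\F_p$. Then $q(\phi)\neq0$, and its image lies in that of $\phi-\zeta$. This proves (\ref{pencil}) for each single $\zeta$.

By semicontinuity it also holds for $\phi-z$ over the field $k(z)$. The graded module of that cokernel is the quotient of $\gr Y\otimes k(z)$ by the symbols of finitely many elements $(\phi-z)\mu_i$. Approximating and clearing denominators, we may take $\mu_i\in Y'[z]$. By generic freeness, the specializations of these symbols give the same Hilbert function at all but finitely many $\zeta$. This proves the uniformity.

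Over $k(z)$, the kernel of $\phi-z$ has dimension less than $d$, by additivity of multiplicities. So it is zero, by purity. Artin-Rees gives a constant $c$ such that, over $k(z)$,
\begin{equation}\label{strict}
(\phi-z)\mu\in\m^RY\ \Longrightarrow\ \mu\in\m^{R-c}Y'.
\end{equation}

\smallskip\noindent{\it Step 2: a module on which $\phi$ acts}. Define
$$
W^+=Y_R[z]/(\phi-z)Y'[z],\qquad W^-=Y_R[z^{-1}]/(z^{-1}\phi-1)Y'[z^{-1}].
$$
Suppose $\mu\in Y_R$ maps to zero in both. Then $\mu=(\phi-z)\alpha(z)=(\phi-z)z^{-1}\beta(z^{-1})$, with polynomials $\alpha$ and $\beta$ over $Y'$. By (\ref{strict}) all coefficients of $\alpha$ lie in $\m^{R-c}Y'$, and so $\mu\in\m^{R-c}Y_R$. Hence the kernel of $Y_R\to W^+\oplus W^-$ has dimension $\ll R^{d-1}$.

On $Y_R$ the operator $\iota_{m'}(f)$ has rank $\gg R^d$. So for one of the two modules, which we call $W$,
\begin{equation}\label{big}
\dim_k\iota_{m'}(f)W\gg R^d.
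\end{equation}
Let $t=z^{\pm1}$ be the variable acting on $W$. Both $Y_R/Y'$ and $Y_R/\phi Y'$ have dimension $\ll R^{d-1}$. With (\ref{pencil}) this has two consequences.
\begin{itemize}
\item[(a)] The image of $\sum_{j\leq R}t^jY_R$ in $W$ has dimension $\ll R^d$. Indeed, each new power of $t$ adds a quotient of $Y_R/Y'$ or of $Y_R/\phi Y'$.
\item[(b)] The kernel on $W$ of a nonzero polynomial in $t$ of degree $e$ has dimension $\ll eR^{d-1}$. Indeed, $W$ is finitely generated over $k[t]$, so the kernel of $t-\zeta$ is no larger than its cokernel.
\end{itemize}
The map $x\mapsto\exp(p^mx)$ is a homomorphism $\LL\to H_m/H_{2m}$, and $H_{2m}$ acts trivially on $Y_R$. So $W$ is a module over the commutative regular ring $\mathcal P=k[[\LL]][t]$, of dimension $N+1$. Its annihilator $J$ is stable under $\Ad H$ and contains all $T_i^{p^m}$. The element $f^\kappa$ lies in $\mathcal P$, and acts as $\iota_{m'}(f)$.

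\smallskip\noindent{\it Step 3: the polynomial}. By (\ref{big}) and (b), we can choose an integer $e\asymp p^m$ such that
\begin{equation}\label{notin}
(fq)^\kappa\notin J\quad\text{for all nonzero $q\in k[t]$ of degree at most $e$.}
\end{equation}
Let $\mathcal U$ be the space of polynomials in $T_1,\dots,T_{2d},t$, of total degree at most $a$ in the $T_i$ and of degree at most $e$ in $t$. Its dimension is $\gg a^{2d}p^m$. This exceeds the bound $O(p^{2md})$ of (a) for a suitable
$$
a\asymp p^{m(1-1/(2d))}.
$$
Choose $\mu\in Y_R$ for which the map $\mathcal U\to W$, $\Phi\mapsto\Phi\mu$, has maximal rank. Let $\Phi\neq0$ lie in its kernel. For any $\mu'\in Y_R$ we have $\Phi\mu'\in\mathcal U\mu$, since otherwise $\mu+\theta\mu'$ would give a larger rank for general $\theta\in k$. Hence $\Phi^2\mu'\in\mathcal U\Phi\mu=0$. As $Y_R$ generates $W$, we have $\Phi^2\in J$.

\smallskip\noindent{\it Step 4: the contradiction}. Let $q(t)$ be a nonzero coefficient of $\Phi$. The Brian\c con-Skoda theorem [HS, Theorem 13.3.3] says that the integral closure of $J^{N+1}$ lies in $J$. By (\ref{notin}) there is therefore a discrete valuation $v$, nonnegative on $\mathcal P$, with
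\begin{equation}\label{bs}
\kappa(v(f)+v(q))<(N+1)v(J).
\end{equation}
Here $v(J)>0$, so all $v(T_i)>0$. Normalize $v$ by $\min_{i\leq N}v(T_i)=1$. It then defines a point $\xi_m$ over a field $C_m$, and a value $t_m\in\OO_{C_m}$ of $t$.

As $v(J)\leq p^m$, inequality (\ref{bs}) gives $v(f)+v(q)<\tau'$. By the choice of $f$, the limit point satisfies $\Delta(\xi_\infty)\neq0$. A fixed power of $f$ lies in the ideal $(T_1,\dots,T_N)$, so (\ref{bs}) also gives $v(J)\gg p^m$.

The polynomial $\Phi(T_1,\dots,T_{2d},t_m)$ has degree at most $a$, and a coefficient of valuation less than $\tau'$. Since $J$ is $H$-stable, this polynomial has valuation at least $v(J)/2$ at every $\xi_m\circ\Ad g$. Proposition \ref{zero} yields, for almost all $m$,
$$
p^m\ll a^{1+\epsilon}\ll p^{m(1-1/(2d))(1+\epsilon)}.
$$
This is false when $\epsilon$ is small.
\end{proof}

\subsection{Finiteness of Hom}

\begin{lem}\label{hom}
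Let $Y$ be a pure $\Omega$-module of dimension $d$ with nilpotent support. Let $I$ be its injective hull as a $\Lambda$-module. Then $\Hom_\Lambda(Y'',I)$ is finite for every $\Omega$-module $Y''$ of dimension at most $d$.
\end{lem}

\begin{proof}
A finite direct sum of critical submodules is essential in $Y$, and $Y''$ has a finite filtration with critical quotients. So we may assume both are critical. Every nonzero submodule of $I$ meets $Y$. Hence a nonzero map from a submodule of $Y''$ to $I$ is injective. If there is a nonzero map $\psi_0:Y''\to I$, then $\psi\mapsto\psi\psi_0^{-1}$ embeds $\Hom_\Lambda(Y'',I)$ in $E(Y)$.
\end{proof}

\section{Tensor products}

We now prove Theorem B. Write $G=G_1\times G'$ and $V=V_1\otimes V'$, and fix nonzero pure tensors $f_1\in V_1$ and $f'\in V'$. Let $\Pi_1$ and $\Pi'$ be the closures of $V_1\otimes f'$ and $f_1\otimes V'$. In this section $H$, $\Lambda$ and $N$ refer to $G_1$, while $H'$ and $\Lambda'$ refer to $G'$.

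\subsection{The local factors}

The span $\sigma$ of $H'f'$ is finite-dimensional and locally algebraic, and $\Pi_1$ is a closed subspace of $\Hom_{H'}(\sigma,\Pi)$. The dual of the latter is the space of $H'$-coinvariants of $\Pi^*\otimes\sigma$, which is finitely generated over $\Lambda[1/p]$. So $\Pi_1$ is admissible. Its locally analytic vectors are locally analytic for $G$, so it has an infinitesimal character. The same holds for $\Pi'$.

\begin{lem}\label{pure}
$\Pi_1^*$ has a $\Lambda$-lattice $M_1$ such that $M_1/pM_1$ is pure of dimension $d=d_{G_1}$.
\end{lem}

\begin{proof}
Start with any lattice $M_0$. By Propositions \ref{generic} and \ref{nilp}, $\dim M_0/p\leq d$. Equivalently, $M_0$ has grade at least $c=N-d$.

Its largest submodule $M_{00}$ of grade greater than $c$ does not change when $H$ shrinks. So $M_{00}[1/p]$ is stable under $G_1$ and $L$, and is dual to a quotient of $\Pi_1$. If this quotient is nonzero, it contains $V_1=W\otimes\pi$. For large $m$, the group $H_m$ acts trivially on the reduction modulo $p$ of a lattice in $W$. Therefore
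$$
\dim\pi^{H_m}\ll\dim_{\F_p}(M_{00}/p)_{H_m}\ll p^{m(d-1)}.
$$
This contradicts largeness. So $M_0$ is pure of grade $c$.

Write $E^j=\Ext^j_\Lambda(-,\Lambda)$. By [Bj], $M_0$ embeds in $\tilde M=E^cE^c(M_0)$, and $E^j$ sends a module of grade $j$ to a pure module of grade $j$. The long exact sequence for multiplication by $p$ shows that $M'=E^c(M_0)$ has no $p$-torsion, and that $M'/p$ has grade $c+1$. Applied again, it shows that $\tilde M$ has no $p$-torsion and that $\tilde M/p\subset E^{c+1}(M'/p)$. Take $M_1=\tilde M\cap M_0[1/p]$, so that $M_1/p\subset\tilde M/p$.
\end{proof}

\subsection{Continuity}

\begin{prop}\label{cont}
The identity of $V$ extends to a continuous surjection $\Pi_1\ho\Pi'\to\Pi$.
\end{prop}

\begin{proof}
Every $y\in V'$ is a finite linear combination of translates of $f'$. So $f\mapsto f\otimes y$ extends to a continuous $G_1$-map $\Pi_1\to\Pi$. Let $\mathcal Q$ be the closure of $V'$ in the Banach space of all such maps, for the {\it operator} norm. The action of $H'$ on $\mathcal Q$ is bounded, and it is continuous since the $H'$-finite vectors $V'$ are dense.

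We claim that $\mathcal Q$ is admissible. Let $M\subset\Pi^*$ be a $\Z_p[[H\times H']]$-lattice, and let $M_1$ be as in Lemma \ref{pure}. The maps whose transpose sends $M$ into $M_1$ form an $H'$-stable open bounded lattice $\mathcal Q^\circ$. Transposition gives an injection
$$
(\mathcal Q^\circ/p)^{H'}\hookrightarrow\Hom_\Lambda\bigl((M/p)_{H'},\,M_1/p\bigr).
$$
By Proposition \ref{nilp}, both $(M/p)_{H'}$ and $M_1/p$ have nilpotent support as modules for $H$. The first has dimension at most $d_{G_1}$, by Proposition \ref{generic}. The second is pure of that dimension. By Lemma \ref{hom} the right side is finite, and the claim follows.

Evaluation at $f_1$ is a continuous $H'$-map $\mathcal Q\to\Pi'$ with dense image. It is injective, because $f_1$ generates $\Pi_1$ topologically. Both sides are admissible, so it is a topological isomorphism. In other words $\|f\otimes y\|\ll\|f\|_{\Pi_1}\|y\|_{\Pi'}$, which is the asserted continuity. The resulting map of admissible representations of $G$ has dense image, and so is surjective.
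\end{proof}

\subsection{Pure tensors in closed subspaces}

\begin{prop}\label{sub}
Let $\Sigma$ be an irreducible admissible unitary representation of $G_1$. Let $\Theta$ be an admissible representation of $G'$ with an infinitesimal character. Every nonzero closed $G_1\times G'$-stable subspace $X\subset\Sigma\ho\Theta$ contains $\Sigma\otimes y$ for some $y\neq0$.
\end{prop}

\begin{proof}
The first task is to find a nonzero map to $X$ from a representation which is admissible for $G_1$ alone. Take the completed tensor product of a $G_1$-stable lattice in $\Sigma^*$ and a lattice in $\Theta^*$, over $\OO_L$. Let $M$ be its image in $X^*$. Let $\mathfrak n$ be the maximal ideal of $\Lambda$.

The nonzero $\Lambda'/p$-module $M/\mathfrak nM$ has nilpotent support, by Proposition \ref{nilp} for $\Theta$. Choose a critical subquotient of the same dimension, with injective hull $I$ over $\Lambda'$. Put
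$$
\mathcal H=\varinjlim_j\Hom_{\Lambda'}(M/\mathfrak n^jM,I).
$$
This consists of the $\Lambda'$-maps $M\to I$ which are killed by a power of $p$ and fixed by an open subgroup of $H$. So it is a smooth representation of $G_1$ over $\OO_L$. Each term of the limit is finite, by Lemma \ref{hom} and d\'evissage. The first term is nonzero, by injectivity of $I$.

Moreover $\mathcal H$ is $p$-divisible. Indeed, suppose $\psi$ kills $\mathfrak n^jM$. By Artin-Rees, the map $p\mu\mapsto\psi(\mu)$ kills $pM\cap\mathfrak n^{j'}M$ for large $j'$. It then extends to $M/\mathfrak n^{j'}M$, by injectivity. Thus the Pontryagin dual $\mathcal H^\vee$ is nonzero, finitely generated over $\Lambda$, and has no $p$-torsion. It is a lattice in the dual of an admissible unitary representation $X_1$ of $G_1$.

The sum $I_0$ of the images of all $\psi\in\mathcal H$ is a countable increasing union of finitely generated, hence compact, $\Lambda'$-modules. Extending step by step, we find a character $\lambda:I_0\to\Q_p/\Z_p$ which is continuous on each of them and nonzero on the image of some $\psi$. Then $\psi\mapsto\lambda\circ\psi$ is a nonzero $\OO_L[G_1]$-map $\mathcal H\to M^\vee$. Its dual $M\to\mathcal H^\vee$ stays nonzero after inverting $p$. So we have a nonzero continuous $G_1$-map $X_1\to X$.

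Divide $X_1$ by the kernel, and pass to a minimal nonzero closed subrepresentation. For some $\mu\in\Theta^*$ the composite with $1\otimes\mu$ is a nonzero map to $\Sigma$, and hence an isomorphism. We obtain a nonzero $G_1$-map $\jmath:\Sigma\to X$.

For every $\mu\in\Theta^*$, the endomorphism $(1\otimes\mu)\jmath$ of $\Sigma$ is a scalar. Choose $u\in\Sigma$ and $u^*\in\Sigma^*$ with $u^*(u)=1$, and put $y=(u^*\otimes1)\jmath(u)$. The scalar is then $\mu(y)$. So $\jmath(u')=u'\otimes y$ for all $u'\in\Sigma$.
\end{proof}

\subsection{Proof of Theorem B}

The representation $\Pi'$ satisfies the hypotheses of the theorem for $G'$, with the same factors $\Pi_2,\dots,\Pi_l$. We argue by induction on $l$. Part (1) is then immediate from Proposition \ref{cont}.

For (2), number the factors so that $\Pi_1,\dots,\Pi_{l-1}$ are irreducible. If the kernel of $\Pi_1\ho\Pi'\to\Pi$ were nonzero, it would contain $f_1\otimes y$ with $y\neq0$, by Proposition \ref{sub}. But on $f_1\otimes\Pi'$ the map is the inclusion of $\Pi'$ in $\Pi$. So $\Pi\simeq\Pi_1\ho\Pi'$, and induction applies to $\Pi'$.

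If $\Pi_l$ is irreducible too, then so is $\Pi'$. For a nonzero closed subrepresentation $X\subset\Pi_1\ho\Pi'$, the $y$ with $\Pi_1\otimes y\subset X$ form a closed subrepresentation of $\Pi'$. It is nonzero by Proposition \ref{sub}, so $X$ is everything. The same argument works over any finite extension of $L$.

For (3), enlarge $L$ and choose an irreducible $\Sigma\subset\Pi_1$. Let $\Pi''$ be the space of $y\in\Pi'$ such that $\Sigma\otimes y$ maps to zero in $\Pi$. It is a closed subrepresentation which does not contain $f'$. The map
$$
\Sigma\ho(\Pi'/\Pi'')\longrightarrow\Pi
$$
is injective by Proposition \ref{sub}, and hence is an isomorphism. The second factor is then an irreducible completion of $V'$, and it factors by induction.

Finally, assume $\dim\Hom_G(V,\Pi)=1$. An endomorphism $\alpha$ of $\Pi_1$ gives a map $V\to\Pi$, through $\alpha\otimes1$ and Proposition \ref{cont}. This map is a multiple of the inclusion. Restricting it to $V_1\otimes f'$ shows that $\alpha$ is a scalar. For a suitable functional $\mu$, the composite
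$$
\Pi_1\subset\Pi\simeq\Sigma\ho(\Pi'/\Pi'')\xrightarrow{1\otimes\mu}\Sigma\subset\Pi_1
$$
is nonzero. It is a scalar, so $\Pi_1=\Sigma$ is irreducible. The same holds for the other factors, by symmetry. \hfill$\square$

\end{document}
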